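\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Bern}{\mathrm{Bern}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\epsilon}
\renewcommand{\hat}{\widehat}

\title{Bayes-Optimal Recovery of Hidden Hamiltonian Cycles\\ in Polynomial Time}
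\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the hidden Hamiltonian cycle model of Bagaria, Ding, Tse, Wu and Xu, each edge of the complete graph carries an independent measurement whose law depends on whether the edge lies on an unknown cycle. Their linear program finds the cycle when the signal is strong. We show that the model is tractable at every signal strength. For every $n$ and all measurement laws, which may vary from edge to edge, the posterior distribution of the cycle can be sampled to average total variation error $\eps$ in time polynomial in $n$ and $1/\eps$. The same holds for hidden cycles and paths of any length. Hence the optimal probability of exact recovery, the optimal number of misclassified edges and the optimal detection error are all attained to within $\eps$ in polynomial time.

We also show that a Metropolis chain started from the empty graph finds a Hamiltonian cycle in the union of a planted one and $G(n,q)$ in expected polynomial time, for every $q$. This removes the density assumption from a 1994 theorem of Broder, Frieze and Shamir. The method further gives Bayes-optimal assembly of a random genome from error-free reads, at every read length and coverage.

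The proofs bound both the mixing time of a chain on near-$2$-factors and the cost of rejecting subtours by one ratio of partition functions. Under the planted law, the mean of this ratio is at most its value before any data are seen.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many estimation problems on graphs have a likelihood that is NP-hard to maximize. For some of them, such as planted clique, the hardness appears to persist on data drawn from the model, and efficient estimators seem to fall well short of the best possible ones. For others an efficient estimator is known to reach the information limit. Results of the second kind are usually proved by computing the limit, analyzing an algorithm, and checking that the answers agree. Each such result therefore covers one recovery criterion in one asymptotic regime.

This paper shows that for hidden cycles, efficient and unrestricted inference can be compared directly, in all regimes at once. We study the following model.

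\begin{definition}[Hidden cycle model]\label{def:model}\hfill

\noindent{\bf Given:} Integers $3\le m\le n$ and, for each edge $e$ of $K_n$, two distributions $P_e,Q_e$ with densities $p_e,q_e$ relative to a common measure.

\noindent{\bf Observation:} A cycle $C^*$ of length $m$ is drawn uniformly from $K_n$. Given $C^*$, we see independent measurements $A=(A_e)$, where $A_e\sim P_e$ for $e\in C^*$ and $A_e\sim Q_e$ for $e\notin C^*$.

\noindent{\bf Inference Problem:} Infer $C^*$ from $A$.
\end{definition}

The case $m=n$, $P_e=P$, $Q_e=Q$ was introduced by Bagaria, Ding, Tse, Wu and Xu~\cite{BDTWX} as a model of genome scaffolding. There the vertices are contigs and $A_e$ counts the Hi-C reads that link two of them. They proved that the fractional $2$-factor linear program returns $C^*$ with high probability if
\begin{equation}
\alpha_n-\log n\to\infty,\qquad \alpha_n\triangleq-2\log\int\sqrt{dP\,dQ},
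\label{eq:BDTWX}
\end{equation}
and that, under a regularity assumption, this condition is necessary to first order. With weaker signal, the data may still determine most of the cycle, or a constant fraction of it, or only its presence. Edge-dependent laws allow for contigs of unequal known lengths, and $m<n$ allows for contigs that do not belong to the chromosome.

For an edge set $S$, let
\[
W_S(A)\triangleq\prod_{e\in S}p_e(A_e)\prod_{e\notin S}q_e(A_e).
\]
Everything that the data say about $C^*$ is contained in the posterior distribution
\begin{equation}
\mu_A(C)=\frac{W_C(A)}{\sum_{C'\in\calH_m}W_{C'}(A)},\qquad C\in\calH_m,
\label{eq:posterior}
\end{equation}
where $\calH_m$ is the set of $m$-cycles of $K_n$. For worst-case $A$, it is NP-hard even to find a cycle in the support of $\mu_A$. Indeed, with $m=n$, $P=\Bern(1)$ and $Q=\Bern(1/2)$, the support is the set of Hamiltonian cycles of an arbitrary graph. Our main result is that $\mu_A$ can be sampled efficiently when $A$ comes from the model. Algorithms receive the numbers $p_e(A_e)$ and $q_e(A_e)$, and arithmetic operations, logarithms and biased coin flips have unit cost.

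\begin{theorem}\label{thm:main}
There are an absolute constant $K$ and a randomized algorithm with the following property. For every instance of Definition~\ref{def:model} and every $\eps\in(0,1)$, the algorithm runs in time at most $(n/\eps)^K$ and outputs an $m$-cycle whose conditional law $\hat\mu_A$ given $A$ satisfies
\[
\E\,\TV(\hat\mu_A,\mu_A)\le\eps .
\]
\end{theorem}

The theorem makes no assumption on the measurement laws and involves no limit in $n$. It implies that the standard inference tasks have no statistical--computational gap.

\begin{corollary}\label{cor:risk}
For every instance of Definition~\ref{def:model}, each of the following can be brought within $\eps$ of its optimum over all procedures, in time $\poly(n,1/\eps)$:
\begin{enumerate}[(i)]
\item the probability of exact recovery, $\Prob\{\hat C=C^*\}$;
\item the expected number $\E|\hat S\sd C^*|$ of misclassified edges, over estimates $\hat S\subset E(K_n)$;
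\item the sum of the two error probabilities in testing the model against $A\sim\prod_eQ_e$.
\end{enumerate}
\end{corollary}

If the laws do not depend on $e$, a random relabeling of the vertices makes these risks the same for every $C^*$, so the procedures are also minimax to within $\eps$. Section~\ref{sec:optimal} treats general losses, and measurement laws that are only known to belong to a given list.

The unweighted problem is older. Broder, Frieze and Shamir~\cite{BFS} hid a Hamiltonian cycle among random edges and asked for \emph{any} Hamiltonian cycle of the resulting graph. They gave a polynomial-time algorithm when the random edges have a sufficiently large constant average degree. To our knowledge, no such algorithm was known for all densities. We show that the Metropolis chain of Section~\ref{sec:chain}, which adds or deletes one edge at a time, is one.

\begin{theorem}\label{thm:find}
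Let $C^*$ be a uniformly random Hamiltonian cycle of $K_n$.
\begin{enumerate}[(a)]
\item Let $G$ be the union of $C^*$ and an independent $G(n,q)$, where $q\in[0,1]$ is arbitrary and unknown. A Metropolis chain on subgraphs of $G$, started from the empty graph, reaches a Hamiltonian cycle in an expected number of steps polynomial in $n$, uniformly in $q$.
\item Let $G$ be the multigraph sum of $C^*$ and an independent configuration-model multigraph with an arbitrary degree sequence. A Hamiltonian cycle of $G$ can be found in expected time polynomial in the number of edges of $G$.
\end{enumerate}
\end{theorem}

These results have three limitations. The polynomials have large degree, and we have not tried to reduce it. We attain the optimal risks without giving formulas for them. Finally, we do not claim to solve the traveling salesman problem on every typical instance. The maximum likelihood tour may be missed when its posterior probability is very small, which costs almost nothing in the risks above.

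The paper is organized as follows. Section~\ref{sec:other} compares our guarantees with earlier ones, and Section~\ref{sec:related} reviews the work on which the proof draws. Section~\ref{sec:warmup} presents the main idea and a simple deterministic estimator. Theorems~\ref{thm:main} and~\ref{thm:find} are proved in Sections~\ref{sec:proof} and~\ref{sec:find}, and Corollary~\ref{cor:risk} in Section~\ref{sec:optimal}. Section~\ref{sec:ext} covers paths, oriented contigs and shotgun assembly.

\section{Performance of Other Algorithms}
\label{sec:other}

Table~\ref{tab:alg} lists the closest earlier guarantees. In its unweighted rows, the background graph is $G(n,\lambda/n)$.

\begin{table}[ht]
\centering\small
\begin{tabular}{l|l|l}
Algorithm & Condition & Guarantee\\ \hline\hline
Rotation and extension \cite{BFS} & unweighted, $\lambda$ a large constant & some Hamiltonian cycle\\ \hline
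Fractional $2$-factor LP \cite{BDTWX} & $\alpha_n-\log n\to\infty$ & exact recovery\\ \hline
Iterative pruning \cite{GSXYa} & unweighted, $\lambda\le1/2$ & almost exact recovery\\
 & unweighted, $\lambda=O(1)$ & partial recovery\\ \hline
Greedy search over trails \cite{GSXYb} & unweighted, $m=\delta n$, & almost exact recovery\\
 & $\lambda<(\sqrt{2\delta}+\sqrt{1-\delta})^{-2}$ & \\ \hline
This paper & none & a posterior sample
\end{tabular}
\caption{Guarantees of polynomial-time algorithms for hidden cycles.}
\label{tab:alg}
\end{table}

\paragraph{Linear programming.}
The converse that matches \eqref{eq:BDTWX} has a $1+o(1)$ factor and assumes that certain Chernoff bounds are tight. Corollary~\ref{cor:risk}(i) needs no such assumption. It also applies inside the transition window, where the optimal success probability is bounded away from $0$ and $1$.

\paragraph{Pruning and greedy methods.}
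Gaudio, Sandon, Xu and Yang~\cite{GSXYa,GSXYb} found the thresholds for almost exact recovery in unweighted graphs and reached them efficiently. They point out that pruning may not have the least possible error beyond the threshold. Corollary~\ref{cor:risk}(ii) attains that error on both sides of the threshold, with or without weights.

\paragraph{Belief propagation.}
Sicuro and Zdeborov\'a~\cite{SZ} used the non-rigorous cavity method to analyze belief propagation for planted $k$-factors. For $k=2$, it estimates edge marginals and ignores connectivity. Theorem~\ref{thm:main} gives the joint law of the whole cycle. It can therefore estimate the posterior probability of a global event, such as four distant contigs appearing in a given order.

The advantage of the present algorithm is accuracy and generality. The methods above are far more practical.

\section{Related Work}
\label{sec:related}

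\paragraph{Sampling Hamiltonian cycles.}
The idea of drawing $2$-factors until one is connected is due to earlier work. Frieze, Jerrum, Molloy, Robinson and Wormald~\cite{FJMRW} used it for random regular graphs, and Dyer, Frieze and Jerrum~\cite{DFJ} for dense graphs. The main difficulty is to bound the number of Hamiltonian cycles from below. The first paper does this by a refined second moment calculation, and the second by a minimum degree condition. Our contribution is to observe that under the planted law a first moment controls this step, and the mixing time as well, whatever the noise.

\paragraph{Canonical paths.}
Our mixing estimate follows the encoding argument of Jerrum and Sinclair~\cite{JS}. We average over pairings of edges, as do Cooper, Dyer and Greenhill~\cite{CDG} and McQuillan~\cite{McQ}. Perfect matchings can be sampled in every bipartite graph~\cite{JSV}, and a recent preprint gives an approximation scheme for general graphs~\cite{OAI}; see also~\cite{LM}. That result offers another way to sample $2$-factors, though not Hamiltonian cycles. We do not use it.

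\paragraph{The planting inequality.}
A planted partition function is rarely much smaller than its mean under the null law. This change of measure goes back at least to Achlioptas and Coja-Oghlan~\cite{AC}. It was used in~\cite{MNSSZ,GSXYa} to prove that recovery of planted subgraphs is impossible in certain regimes. Lemma~\ref{lmm:avg} is a version of it, used here to bound a running time.

\paragraph{Other planted structures.}
Sharp thresholds are known for planted matchings~\cite{MMX,DWXYa} and for hidden nearest neighbor graphs~\cite{DWXYb}; see~\cite{HL} for other weighted sparse graphs. Our method does not cover the $2k$-nearest neighbor graph for $k\ge2$, whose copies form a superpolynomially small fraction of all $2k$-regular graphs. Theorem~\ref{thm:find}(a) contrasts with the failure of the Metropolis process for planted clique~\cite{Jer}.

\section{Proof Techniques and a Simpler Result}
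\label{sec:warmup}

\subsection{Proof Techniques}

The analysis in~\cite{BDTWX} shows that the optimum of a relaxation has no subtours. With weak signal this cannot be expected, so we ask for less: that single cycles carry an inverse polynomial share of the likelihood of the relaxation. Before any data are seen, this is a counting statement about $K_n$. The following lemma shows that, on average, the data cannot make the share worse.

\begin{lemma}[Averaging]\label{lmm:avg}
Let $\nu$ be a finite measure on a countable set $\calF$, and let $\calH\subset\calF$ have $\nu(\calH)>0$. For each $S\in\calF$ let $W_S$ be a probability density, all relative to one measure. Draw $S^*\sim\nu(\cdot\mid\calH)$ and then $A\sim W_{S^*}$. For $\calG\subset\calF$ put $Z(\calG)=\sum_{S\in\calG}\nu(S)W_S(A)$. Then $Z(\calH)>0$ almost surely, and
\[
\E\left[\frac{Z(\calF)}{Z(\calH)}\right]\le\frac{\nu(\calF)}{\nu(\calH)} .
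\]
\end{lemma}
\begin{proof}
The density of $A$ is $Z(\calH)/\nu(\calH)$. The expectation is therefore the integral of $Z(\calF)/\nu(\calH)$ over the set where $Z(\calH)>0$. Each $W_S$ integrates to one.
\end{proof}

The members of $\calF$ need not be feasible solutions. We will take $\calF$ to include graphs that violate the degree constraints in a few places, because their total weight controls the mixing time of our Markov chain.

\subsection{Ranking $2$-factors}

For exact recovery, a deterministic algorithm suffices. Let $m=n$. List the $N$ most likely $2$-factors in decreasing order of $W_S(A)$, and let $\hat C_N$ be the first Hamiltonian cycle on the list, if there is one. Lawler's procedure~\cite{Law} produces the list by solving $O(n^2N)$ maximum-weight $2$-factor problems with some edges forced or forbidden. For $N=1$ this is the integer $2$-factor relaxation of~\cite{BDTWX}.

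\begin{proposition}\label{prop:rank}
For all measurement laws,
\[
\Prob\{\hat C_N=C^*\}\ \ge\ \max_{\hat C}\Prob\{\hat C=C^*\}-\frac{2\sqrt n}{N}.
\]
\end{proposition}
\begin{proof}
Let $\calF$ be the set of $2$-factors of $K_n$. A $2$-factor with $j$ cycles has $2^j$ orientations, each of which is a permutation with $j$ cycles. Hence
\[
|\calF|\le\sum_{\sigma\in S_n}2^{-\mathrm{cyc}(\sigma)}=\prod_{i=0}^{n-1}\Big(i+\frac12\Big)=n!\binom{2n}{n}4^{-n}\le\frac{n!}{\sqrt n}=2\sqrt n\,|\calH_n| .
\]
Put $W^{\max}=\max_{C\in\calH_n}W_C$. The optimal success probability is $|\calH_n|^{-1}\int W^{\max}$. If the list contains a Hamiltonian cycle, then $\hat C_N$ has likelihood $W^{\max}$. Otherwise all $N$ listed $2$-factors have likelihood at least $W^{\max}$, so $W^{\max}\le N^{-1}\sum_{S\in\calF}W_S$. Integrating over this second event shows that the loss is at most $|\calF|/(N|\calH_n|)$.
\end{proof}

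In the Poisson and Gaussian models of~\cite{BDTWX}, the ranking is by total edge weight. The estimator then needs no knowledge of the parameters.

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

\subsection{Graph Notations}

Let $M=\binom n2$. We identify a subgraph of $K_n$ with its edge set $S$, write $S_v$ for the edges of $S$ at $v$, and write $S^e=S\sd\{e\}$. A \emph{half-edge} is a pair $(v,e)$ with $v\in e$.

Fix a set $D$ of allowed degrees. We take $D=\{0,2\}$, except in the proof of Theorem~\ref{thm:find}(b), where $D=\{2\}$. Lemmas~\ref{lmm:path}--\ref{lmm:gap} hold for both choices. A set of edges at a vertex is \emph{legal} if its size lies in $D$. Define the \emph{defect} of $S$ and the families $\Omega_k$ by
\[
\df(S)=\sum_v\dist(|S_v|,D),\qquad \Omega_k=\{S:\df(S)\le k\}.
\]
The defect is even, because each term has the parity of $|S_v|$. The members of $\Omega_0$ are vertex-disjoint unions of cycles.

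A \emph{product weight} is a function $w(S)=\prod_{e\in S}a_e\prod_{e\notin S}b_e$ with $a_e,b_e\ge0$. We write $Z(\calG)=\sum_{S\in\calG}w(S)$ and $Z_k=Z(\Omega_k)$. Comparing factors edge by edge gives
\begin{equation}
w(I\sd X)\,w(F\sd X)=w(I)\,w(F)\qquad\text{whenever }X\subset I\sd F .
\label{eq:swap}
\end{equation}

\subsection{Proof Outline}
\label{sec:chain}

The \emph{Metropolis chain} for $w$ has state space $\{S\in\Omega_2:w(S)>0\}$. From $S$, it stays put with probability $1/2$. Otherwise it picks a uniformly random edge $e$ of $K_n$ and, if $S^e\in\Omega_2$, moves to $S^e$ with probability $\min\{1,w(S^e)/w(S)\}$. The chain is reversible with respect to $\pi=w/Z_2$. Its Dirichlet form is
\begin{equation}
\calE(f)=\frac1{4MZ_2}\sum_{S,e}\min\{w(S),w(S^e)\}\,\big(f(S)-f(S^e)\big)^2 ,
\label{eq:dirichlet}
\end{equation}
where the sum is over the pairs for which $S$ and $S^e$ are both states.

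We will take $w(S)=z^{|S|}W_S(A)$ for a suitable $z>0$. Then $\pi$ conditioned on $\calH_m$ is the posterior \eqref{eq:posterior}. The algorithm runs the chain until it has mixed and accepts the result if it is an $m$-cycle. For $\calH\subset\Omega_0$ with $Z(\calH)>0$, set
\begin{equation}
\rho\triangleq\frac{Z_4}{Z(\calH)} .
\label{eq:rho}
\end{equation}
The acceptance probability $\pi(\calH)$ is at least $1/\rho$. Section~\ref{sec:decomp} shows that the relaxation time is $O(n^7\rho)$ for every product weight. Section~\ref{sec:count} and Lemma~\ref{lmm:avg} show that $\E\rho$ is polynomial in $n$.

\subsection{Edge Decomposition}
\label{sec:decomp}

Fix $I\in\Omega_2$ and $F\in\Omega_0$, and let $U=I\sd F$. We construct a random path from $I$ to $F$ that flips each edge of $U$ once.

First, at each vertex $v$ choose $T_v\subset U_v$ with $|T_v|=\dist(|I_v|,D)$ such that $J_v\triangleq I_v\sd T_v$ is legal. We use the following rule, with ties broken lexicographically.
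\begin{itemize}
\item If $I_v$ is legal, let $T_v=\emptyset$.
\item If $|I_v|>2$, take $|I_v|-2$ edges of $I_v\setminus F_v$.
\item If $I_v$ is not legal, $|I_v|<2$ and $|F_v|=2$, take $2-|I_v|$ edges of $F_v\setminus I_v$.
\item In the remaining case $|I_v|=1$ and $F_v=\emptyset$, and we let $T_v=I_v$.
\end{itemize}
Call the half-edges $(v,e)$ with $e\in T_v$ \emph{loose}. There are $\df(I)\in\{0,2\}$ of them.

Next, pair the other half-edges of $U$ at each vertex. Since $J_v$ and $F_v$ are legal, the set $U_v\setminus T_v=J_v\sd F_v$ has $0$, $2$ or $4$ elements. If it has two, pair them. If it has four, pair each edge of $J_v$ with an edge of $F_v$, choosing one of the two ways uniformly and independently of other vertices. Denote the resulting system of pairs by $\psi$. By construction,
\begin{equation}
\text{flipping any union of pairs at $v$, in $J_v$ or in $F_v$, gives a legal set.}
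\label{eq:legal}
\end{equation}

Joining the edges of $U$ along the pairs splits $U$ into closed trails, together with one open trail if there are loose half-edges. List the edges of $U$ as $e_1,\dots,e_r$ by traversing the open trail first and then the closed trails, one after another. The order of the trails, their starting points and their directions are fixed by a lexicographic rule that depends only on $(U,\psi)$. Note that $r\le|I|+|F|\le2n+1$. For $0\le t\le r$ put
\[
X_t=\{e_1,\dots,e_t\},\qquad S_t=I\sd X_t,\qquad R_t=F\sd X_t .
\]
Then $S_0=I$ and $S_r=F$.

\begin{lemma}[Intermediate graphs]\label{lmm:path}
For every $t$, we have $S_t\in\Omega_2$ and $R_t\in\Omega_4$. If $w(I)w(F)>0$, then $w(S_t)>0$.
\end{lemma}
\begin{proof}
Call a pair \emph{split} at time $t$ if exactly one of its two edges lies in $X_t$. At a vertex $v$, the graph $S_t$ is obtained from $J_v$ by flipping some whole pairs, one edge of each split pair, and the loose half-edges that are not in $X_t$. Likewise, $R_t$ is obtained from $F_v$ by flipping some whole pairs, one edge of each split pair, and the loose half-edges that are in $X_t$. By \eqref{eq:legal},
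\begin{align*}
\df(S_t)&\le\#\{\text{split pairs}\}+\#\{\text{loose half-edges not in }X_t\},\\
\df(R_t)&\le\#\{\text{split pairs}\}+\#\{\text{loose half-edges in }X_t\}.
\end{align*}
At $t=0$ no pair is split. Partway along the open trail, one pair is split and exactly one of the two loose half-edges is in $X_t$. At all other times, every loose half-edge is in $X_t$ and at most two pairs are split, namely those at the two ends of the traversed part of the current closed trail. This proves the first claim. The second follows from \eqref{eq:swap}.
\end{proof}

Define the load on a transition by
\[
\Phi(S,e)=\sum_{I\in\Omega_2}\sum_{F\in\Omega_0}w(I)\,w(F)\ \Prob_\psi\{\text{the path from $I$ to $F$ steps from $S$ to $S^e$}\}.
\]

\begin{lemma}[Enumeration of paths]\label{lmm:load}
There is an absolute constant $c_0$ such that
\[
\Phi(S,e)\le c_0\,n^4\,Z_4\,\min\{w(S),w(S^e)\}.
\]
\end{lemma}
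\begin{proof}
Consider a triple $(I,F,\psi)$ whose path has $S_t=S$ and $e_{t+1}=e$, and let $R=R_t$. Given $(S,e)$, the triple is determined by $(R,\psi)$. Indeed, $U=S\sd R$, the pair $(U,\psi)$ determines the ordering of $U$, and $X_t$ is the set of edges before $e$. Then $I=S\sd X_t$ and $F=R\sd X_t$.

Fix $R$, and let $k$ be the number of vertices with $|U_v|=4$. We count the systems $\psi$ that can occur. At most four vertices carry a loose half-edge or a pair that is split at time $t$. There are at most $n^4$ ways to choose a list of four vertices that includes all of these. At each listed vertex $|U_v|\le6$, so there are at most $76$ partial pairings of $U_v$.

At every other vertex $|U_v|\in\{0,2,4\}$, and the pairing is forced unless $|U_v|=4$. In that case each pair consists of one edge of $I$ and one edge of $F$, and it has been flipped entirely or not at all. So each pair consists of one edge of $S$ and one edge of $R$, which leaves two possibilities. Altogether at most $(76n)^4\,2^k$ systems $\psi$ occur.

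Every vertex with $|U_v|=4$ and no loose half-edge makes an independent binary choice. Each system therefore has probability at most $2^{-(k-2)}$ given its $(I,F)$. Hence the probabilities of the triples that share a given $R$ sum to at most $c_0n^4$, where $c_0=4\cdot76^4$.

By \eqref{eq:swap}, all these triples satisfy
\[
w(I)w(F)=w(S)w(R)=w(S^e)w(R^e).
\]
By Lemma~\ref{lmm:path}, both $R=R_t$ and $R^e=R_{t+1}$ lie in $\Omega_4$. Summing $w(S)w(R)$ over $R$ gives $\Phi(S,e)\le c_0n^4Z_4\,w(S)$. Summing $w(S^e)w(R^e)$ gives $\Phi(S,e)\le c_0n^4Z_4\,w(S^e)$.
\end{proof}

\begin{lemma}[Mixing and hitting]\label{lmm:gap}
There is an absolute constant $c$ such that the following holds. Let $\calH\subset\Omega_0$ have $Z(\calH)>0$, and put $\tau=cn^7\rho$. Let $(Y_t)$ be the Metropolis chain started from a state $S$. Then both
\[
\TV\big(\mathrm{Law}(Y_t),\pi\big)\qquad\text{and}\qquad\Prob\{Y_0,\dots,Y_t\notin\calH\}
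\]
are at most $\pi(S)^{-1/2}e^{-t/\tau}$.
\end{lemma}
\begin{proof}
Let $f$ be a real function on the states. Apply the Cauchy--Schwarz inequality along each path, and then use Lemma~\ref{lmm:load} and \eqref{eq:dirichlet}:
\begin{align*}
\sum_{I\in\Omega_2}\sum_{F\in\calH}w(I)w(F)\big(f(I)-f(F)\big)^2
&\le(2n+1)\sum_{S,e}\Phi(S,e)\big(f(S)-f(S^e)\big)^2\\
&\le cn^7Z_4Z_2\,\calE(f).
\end{align*}
Dividing by $Z_2Z(\calH)$ gives
\begin{equation}
\sum_{F\in\calH}\frac{w(F)}{Z(\calH)}\ \E_\pi\big[(f-f(F))^2\big]\le\tau\,\calE(f).
\label{eq:poincare}
\end{equation}
The left side is at least $\Var_\pi f$, so the spectral gap is at least $1/\tau$. The chain is lazy, so its eigenvalues are nonnegative. The first bound is now the standard $L^2$ bound for reversible chains.

If $f$ vanishes on $\calH$, then \eqref{eq:poincare} reads $\E_\pi f^2\le\tau\calE(f)$. Thus the transition matrix $P_0$ restricted to the states outside $\calH$ has norm at most $1-1/\tau$ on $L^2(\pi)$. For $S\notin\calH$, the second probability equals $(P_0^t1)(S)$. This is at most $\pi(S)^{-1/2}\|P_0^t1\|_{L^2(\pi)}\le\pi(S)^{-1/2}e^{-t/\tau}$.
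\end{proof}

\subsection{Counting in the Complete Graph}
\label{sec:count}

The next lemma does not involve the data. The parameter $z$ is chosen to favor graphs that cover about $m$ vertices.

\begin{lemma}\label{lmm:count}
Let $z=1/(n-m+1)$ and $\nu(S)=z^{|S|}$. Then $\nu(\Omega_4)\le12n^{14}\,\nu(\calH_m)$.
\end{lemma}
\begin{proof}
Let $(n)_j=n!/(n-j)!$ and $t_j=(n)_jz^j$. Since $t_{j+1}/t_j=(n-j)/(n-m+1)$, the sequence $t_j$ is largest at $j=m$. Also $\nu(\calH_m)=t_m/(2m)$.

Let $S\in\Omega_4$. While some vertex has degree at least three, delete one of its edges. This lowers the defect at that vertex by one and raises the defect at the other endpoint by at most one. After at most four deletions we obtain a graph $S'\in\Omega_4$ with maximum degree at most two.

The graph $S'$ consists of cycles, isolated vertices, and $i\le2$ nontrivial paths. If it covers $j$ vertices, it has $j-i$ edges. Orient its components and close up each path. This describes $S'$ by a permutation of a $j$-element set together with $i$ marked vertices, so there are at most $(n)_j\,n^i$ possibilities. Since $1/z\le n$, the total weight of all possible $S'$ is at most
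\[
\sum_{j=0}^n\sum_{i=0}^2(n)_j\,n^iz^{j-i}\le3n^4(n+1)\,t_m .
\]
Since $z\le1$, restoring the deleted edges multiplies this by at most $(1+M)^4\le n^8$. Hence $\nu(\Omega_4)\le6n^{13}t_m\le12n^{14}\nu(\calH_m)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We prove a slightly more general statement, which is used again in Section~\ref{sec:ext}. Theorem~\ref{thm:main} is the case $\calH=\calH_m$, with $\nu$ and $\kappa=12n^{14}$ from Lemma~\ref{lmm:count}.

\begin{proposition}\label{prop:general}
Let $\nu$ be a product weight, and let $\calH\subset\Omega_0$ have $\nu(\calH)>0$. Suppose we are given a polynomial-time membership test for $\calH$, one member of $\calH$, and a number $\kappa\ge\nu(\Omega_4)/\nu(\calH)$. If $C^*$ in Definition~\ref{def:model} is instead drawn from $\nu(\cdot\mid\calH)$, then its posterior can be sampled to average total variation error $\eps$ in time $\poly(n,\kappa,1/\eps)$.
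\end{proposition}
\begin{proof}
The function $w(S)=\nu(S)W_S(A)$ is a product weight, and $\pi(\cdot\mid\calH)$ is the posterior. Set
\[
B=\frac{2\kappa}{\eps},\qquad\eta=\frac{\eps}{8B},\qquad
T=\Big\lceil cn^7B\log\frac{2^MB}{\eta}\Big\rceil,\qquad
N=\Big\lceil2B\log\frac4\eps\Big\rceil .
\]
The algorithm has three steps.
\begin{enumerate}
\item Find $S^\circ\in\Omega_0$ of maximum weight.
\item Make $N$ independent runs of the Metropolis chain from $S^\circ$, each of length $T$.
\item Output the first final state that lies in $\calH$. If there is none, or if $w(S^\circ)=0$, output the given member of $\calH$.
\end{enumerate}

Step 1 reduces to weighted matching by a form of Tutte's construction~\cite{Tut}. Give each vertex $v$ two \emph{slots}, joined by an edge of weight $1$. Give each edge $e=uv$ with $u<v$ two \emph{ports} $(u,e)$ and $(v,e)$, joined by an edge of weight $b_e$. Join $(u,e)$ to both slots of $u$ with weight $a_e$, and join $(v,e)$ to both slots of $v$ with weight $1$. In a perfect matching, the edges $e$ whose ports are matched to slots form a graph $S\in\Omega_0$, and the product of the matching weights is $w(S)$. Every $S\in\Omega_0$ arises in this way. Delete the edges of weight zero, take logarithms, and apply Edmonds' algorithm~\cite{Edm}. The total running time is thus polynomial on every input.

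Lemma~\ref{lmm:avg} with $\calF=\Omega_4$ gives $\E\rho\le\kappa$, so $\Prob\{\rho>B\}\le\eps/2$. Suppose that $\rho\le B$. Then $\pi(\calH)\ge1/B$. Also $w(S^\circ)\ge2^{-M}Z(\calH)$, so $\pi(S^\circ)\ge2^{-M}/B$. By Lemma~\ref{lmm:gap}, the law of each final state is within $\eta$ of $\pi$.

Each run therefore ends in $\calH$ with probability at least $1/(2B)$, and all runs fail with probability at most $\eps/4$. Conditioned on lying in $\calH$, a final state has a law within $2\eta/\pi(\calH)\le\eps/4$ of $\pi(\cdot\mid\calH)$. The three errors add up to at most $\eps$.
\end{proof}

\section{Finding a Hamiltonian Cycle at Every Density}
\label{sec:find}

We now prove Theorem~\ref{thm:find}. Take $\calH=\calH_n$. Summing the tail bound of Lemma~\ref{lmm:gap} shows that the mean time to reach $\calH_n$ from a state $S$ is
\begin{equation}
O\Big(n^7\rho\,\big(1+\log\tfrac1{\pi(S)}\big)\Big).
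\label{eq:hit}
\end{equation}
This bound is linear in $\rho$, so a first moment suffices for expected polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:find}(a)]
Condition on $k=|G|-n$, which is observed. Then $G$ consists of $C^*$ and $k$ uniformly chosen other edges. Use the weight
\[
w(S)=\hat q^{\,-|S|}\,\mathbf 1\{S\subset G\},\qquad \hat q=\frac{\max\{k,1\}}{M-n},
\]
where we may assume $n\ge4$. Up to a factor that does not depend on $S$, this is the likelihood $W_S$ of the model with $P=\Bern(1)$ and $Q=\Bern(\hat q)$. In that model $\E\rho\le12n^{14}$, by Lemmas~\ref{lmm:avg} and~\ref{lmm:count} with $z=1$.

Our conditional law of $G$ is the law of that model conditioned on having $k$ extra edges. If $k\ge1$, then $k$ is a mode of the binomial number of extra edges, so this event has probability at least $1/(M+1)$. If $k=0$, it has probability at least $1/4$. In both cases $\E[\rho\mid k]=O(n^{16})$.

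Finally, every $S\in\Omega_2$ has at most $n+1$ edges, so $1/\pi(\emptyset)=Z_2\le2^MM^{n+1}$. By \eqref{eq:hit}, the expected number of steps is $O(n^{25})$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:find}(b)]
Take $D=\{2\}$ and $w(S)=\prod_{e\in S}G_e$, where $G_e$ is the multiplicity of $e$ in $G$. Thus $w(S)$ counts the copies of $S$ in $G$. Let $d_v\ge2$ be the degrees of $G$, which are not random, and let $H=\sum_vd_v$. Let $\Prob_0$ denote the configuration model with degrees $(d_v)$.

A pairing of these $H$ half-edges with a marked copy of a Hamiltonian cycle is specified by three choices. These are the cycle, the half-edges that it uses, and a pairing of the remaining half-edges. The second choice can be made in $\prod_vd_v(d_v-1)$ ways, whatever the cycle. Hence the law of $G$ has density $Z(\calH_n)/\E_0Z(\calH_n)$ with respect to $\Prob_0$. As in Lemma~\ref{lmm:avg}, it follows that
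\[
\E\rho\le\frac{\E_0Z_4}{\E_0Z(\calH_n)} .
\]

For a simple graph $S$ with $|S_v|\le d_v$ for all $v$,
\[
\E_0\,w(S)=\frac{\prod_v(d_v)_{|S_v|}}{(H-1)(H-3)\cdots(H-2|S|+1)},
\]
and $\E_0\,w(S)=0$ for all other $S$. If $S\in\Omega_4$, then $\sum_v\big||S_v|-2\big|\le4$ and $|S|\ge n-2$. So the numerator is at most $H^4$ times its value for a Hamiltonian cycle, and the denominator is at least $H^{-2}$ times its value for a Hamiltonian cycle. The present $\Omega_4$ is contained in the one for $D=\{0,2\}$, so Lemma~\ref{lmm:count} gives $\E\rho\le12n^{14}H^6$.

Start the chain from any simple $2$-factor $S$ of $G$. One is found by the matching reduction above, with the edges between slots removed. Since $Z_2\le2^H$ and $w(S)\ge1$, we have $\pi(S)\ge2^{-H}$. The claim follows from \eqref{eq:hit}.
\end{proof}

\section{Information-theoretic Optimality}
\label{sec:optimal}

We treat testing, unknown noise and recovery together. Suppose we are given $J$ instances of Definition~\ref{def:model} on the same $n$ vertices, indexed by $\theta\in[J]$. Each has its own cycle length and its own densities $p_{\theta,e},q_{\theta,e}$, relative to a measure that does not depend on $\theta$. An index $\theta^*$ is drawn from a known prior, and $(C^*,A)$ is drawn from instance $\theta^*$. The hypothesis that no cycle is present is the instance with $P_e=Q_e$.

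\begin{theorem}\label{thm:list}
In time $\poly(n,J,1/\eps)$ one can compute from $A$ a random pair $(\hat\theta,\hat C)$ such that the laws of $(\hat\theta,\hat C,A)$ and $(\theta^*,C^*,A)$ are within $\eps$ in total variation.
\end{theorem}
\begin{proof}
Number the edges $1,\dots,M$. In instance $\theta$, the density of $A_t$ given $A_1,\dots,A_{t-1}$ is
\begin{equation}
x_{\theta,t}\,p_{\theta,t}+(1-x_{\theta,t})\,q_{\theta,t},\qquad
x_{\theta,t}\triangleq\Prob_\theta\{\text{edge }t\in C^*\mid A_1,\dots,A_{t-1}\}.
\label{eq:predict}
\end{equation}
Observing only $A_1,\dots,A_{t-1}$ is again an instance of Definition~\ref{def:model}, in which the remaining measurements are uninformative. By averaging polynomially many outputs of Theorem~\ref{thm:main}, we obtain $\hat x_{\theta,t}\in[0,1]$ with
\[
\E_\theta|\hat x_{\theta,t}-x_{\theta,t}|\le\frac{\eps}{3M}.
\]
This estimate is a function of $A_1,\dots,A_{t-1}$ and of the algorithm's random choices $\xi$.

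Define a second law for $(\theta,\xi,A)$. Draw $\theta$ and $\xi$ as before, and generate $A$ sequentially from \eqref{eq:predict} with $\hat x_{\theta,t}$ in place of $x_{\theta,t}$. Coupling the two laws one edge at a time shows that they are within $\eps/3$ in total variation. Under the second law, the posterior of $\theta$ given $(\xi,A)$ is explicit. It is proportional to the prior times
\[
\prod_{t=1}^M\Big(\hat x_{\theta,t}\,p_{\theta,t}(A_t)+(1-\hat x_{\theta,t})\,q_{\theta,t}(A_t)\Big).
\]
Draw $\hat\theta$ from this distribution, choosing arbitrarily if it is undefined.

If $(\xi,A)$ came from the second law, then $(\hat\theta,\xi,A)$ would have exactly the second law. By the triangle inequality, under the true law $(\hat\theta,A)$ is within $2\eps/3$ of $(\theta^*,A)$. Finally, draw $\hat C$ by applying Theorem~\ref{thm:main} to instance $\hat\theta$ with error $\eps/3$.
\end{proof}

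\begin{corollary}\label{cor:loss}
Let $\calA$ be a finite set of actions and let $\ell(\theta,C,a)\in[0,1]$ be a loss. Suppose that, given any list of pairs $(\theta_i,C_i)$, an action minimizing $\sum_i\ell(\theta_i,C_i,a)$ can be found in polynomial time. Then the Bayes risk is attained to within $\eps$ in time $\poly(n,J,\log|\calA|,1/\eps)$.
\end{corollary}
\begin{proof}
Run the algorithm of Theorem~\ref{thm:list} with error $\eps/4$, independently $N$ times on the same $A$, and minimize the empirical loss. Let $r_A(a)$ be the posterior expected loss and let $\hat r_A(a)$ be the empirical one. Hoeffding's lemma and the total variation bound give
\[
\E\max_{a\in\calA}|\hat r_A(a)-r_A(a)|\le\frac\eps4+\sqrt{\frac{\log(2|\calA|)}{2N}} .
\]
The excess risk is at most twice this quantity. Take $N=\lceil8\eps^{-2}\log(2|\calA|)\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:risk}]
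For (i), the empirical minimizer is the most frequent sampled cycle. For (ii), use the loss $|a\sd C|/M$ and accuracy $\eps/M$. The minimizer keeps the edges that appear in more than half of the samples. For (iii), take $J=2$ with the uniform prior, the loss $\mathbf 1\{a\ne\theta\}$ and accuracy $\eps/2$. The minimizer is the more frequent index.
\end{proof}

\section{Paths, Oriented Contigs and Shotgun Reads}
\label{sec:ext}

\subsection{Paths and Oriented Contigs}

A linear chromosome corresponds to a uniformly random path on $m\ge2$ of the $n$ vertices. Add a new vertex whose measurements are uninformative, and join it to both ends of the path. The result is a uniformly random $(m+1)$-cycle through the new vertex. Such cycles form a fraction $(m+1)/(n+1)$ of all $(m+1)$-cycles of $K_{n+1}$. By Lemma~\ref{lmm:count}, Proposition~\ref{prop:general} applies with polynomial $\kappa$.

To infer the orientations of contigs as well as their order, let the $n$ vertices be the contig ends. Let $\Gamma$ be the known perfect matching that joins the two ends of each contig. Take $\nu(S)=\mathbf 1\{\Gamma\subset S\}$, and let $\calH$ consist of the $(n-2)!!$ Hamiltonian cycles that contain $\Gamma$. If $S\in\Omega_4$ contains $\Gamma$, then deleting at most four edges from $S\setminus\Gamma$ leaves a matching that misses at most four vertices. Such a matching is a perfect matching with at most two edges removed. Hence $\nu(\Omega_4)\le(1+M)^6(n-1)!!$, and Proposition~\ref{prop:general} applies with $\kappa=n^{13}$.

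\subsection{Shotgun Assembly}

Lemma~\ref{lmm:avg} does not require independent measurements. We illustrate this with the step that precedes scaffolding, where the data are overlaps between reads and are strongly dependent.

A circular genome of length $\Lambda$ has i.i.d.\ letters with a known rational law $u$ on a fixed alphabet. We choose $n$ distinct positions uniformly at random, in random order. We observe the strings $r_1,\dots,r_n$ of length $L\le\Lambda$ that start at these positions, but not the positions themselves. The genome is defined up to rotation, so we place the start of $r_1$ at the origin.

Apart from the positions being distinct, this is the model of Motahari, Bresler and Tse~\cite{MBT}. They found the first-order threshold for perfect assembly and showed that greedy merging attains it. Natural worst-case formulations of assembly are NP-hard~\cite{MGMB}.

\begin{theorem}\label{thm:shotgun}
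For all $\Lambda$, $L$ and $n$, the posterior distribution of the genome given the reads can be sampled to average total variation error $\eps$, in time polynomial in $\Lambda$, $1/\eps$ and the bit length of $u$.
\end{theorem}

We use the following consequence of the theorem of Jerrum, Sinclair and Vigoda~\cite{JSV} and the reduction from sampling to counting~\cite{JVV}. Let $(K_{ij})$ be a nonnegative rational matrix with positive permanent. In time polynomial in its bit length and $1/\delta$, one can draw a permutation $\sigma$ whose law is within $\delta$ in total variation of the law proportional to $\prod_iK_{i\sigma(i)}$.

\begin{proof}
A \emph{layout} is a pair $(\sigma,d)$, where $\sigma$ is a permutation of $[n]$ and $d\in\{1,2,\dots\}^n$. It states that read $\sigma(i)$ is the next read after read $i$ and starts $d_i$ positions later. Let $\calH$ be the set of layouts in which $\sigma$ is an $n$-cycle and $\sum_id_i=\Lambda$. The true layout is uniform on $\calH$ and is independent of the genome.

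We define a law for the reads under every layout. For each cycle of $\sigma$, draw an independent circular genome whose length is the sum of the gaps on that cycle. Read it at the prescribed positions, wrapping around as often as necessary. The probability of $(r_1,\dots,r_n)$ is then $\prod_ik_{d_i}(r_i,r_{\sigma(i)})$, where
\[
k_d(r,r')=\mathbf 1\{r(d+j)=r'(j)\text{ for }1\le j\le L-d\}\prod_{j=1}^{\min\{d,L\}}u(r(j)).
\]
To see this, note first that the overlap conditions are necessary. When they hold, repeated use of them identifies every letter of every read with one of the first $\min\{d_i,L\}$ letters of some read $i$. These letters occupy distinct positions and are independent.

Let $\nu$ be the law under which $\sigma$ is a uniform permutation and the gaps are independent with probabilities $g(d)=s(1-s)^{d-1}$, where $s=n/\Lambda$. Then $\nu(\cdot\mid\calH)$ is uniform, and
\[
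\nu(\calH)=\frac1n\binom{\Lambda-1}{n-1}s^n(1-s)^{\Lambda-n}
=\frac1\Lambda\,\Prob\{\mathrm{Binom}(\Lambda,s)=n\}\ge\frac1{\Lambda(\Lambda+1)} .
\]
Put $B=2\Lambda(\Lambda+1)/\eps$. By Lemma~\ref{lmm:avg} and Markov's inequality, with probability at least $1-\eps/2$ over the true reads, the posterior under the prior $\nu$ gives $\calH$ mass at least $1/B$.

This posterior can be sampled. Its marginal on $\sigma$ is proportional to $\prod_iK_{i\sigma(i)}$, where
\[
K_{ij}=\sum_{d\ge1}g(d)\,k_d(r_i,r_j).
\]
The terms with $d\ge L$ form a geometric series, so $K_{ij}$ is a rational number of polynomial bit length. Given $\sigma$, the gaps are independent with explicit laws. All gaps larger than $\Lambda$ may be merged into one value, since they lead to rejection.

Draw $N=\lceil2B\log(4/\eps)\rceil$ layouts in this way, each with error $\eps/(4N)$, and keep the first that lies in $\calH$. With exact draws, the retained layout would have the true posterior law. On the event above, no layout would be retained with probability at most $\eps/4$. The approximate draws add an error of at most $\eps/4$. Finally, write the reads at the positions given by the layout, and fill the uncovered positions independently from $u$. This is the exact conditional law of the genome given the layout and the reads.
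\end{proof}

As in Corollary~\ref{cor:loss}, the most frequent of polynomially many samples attains the optimal probability of perfect assembly to within $\eps$. The argument uses error-free reads. With sequencing errors, the likelihood no longer factors over consecutive reads, and we make no claim for that case.

\begin{thebibliography}{99}\small

\bibitem{AC} D.~Achlioptas and A.~Coja-Oghlan. Algorithmic barriers from phase transitions. In \emph{FOCS}, 2008.

\bibitem{BDTWX} V.~Bagaria, J.~Ding, D.~Tse, Y.~Wu, and J.~Xu. Hidden Hamiltonian cycle recovery via linear programming. \emph{Operations Research}, 68(1):53--70, 2020. arXiv:1804.05436.

\bibitem{BFS} A.~Broder, A.~Frieze, and E.~Shamir. Finding hidden Hamiltonian cycles. \emph{Random Structures \& Algorithms}, 5, 1994.

\bibitem{CDG} C.~Cooper, M.~Dyer, and C.~Greenhill. Sampling regular graphs and a peer-to-peer network. \emph{Combinatorics, Probability and Computing}, 16, 2007.

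\bibitem{DWXYb} J.~Ding, Y.~Wu, J.~Xu, and D.~Yang. Consistent recovery threshold of hidden nearest neighbor graphs. arXiv:1911.08004.

\bibitem{DWXYa} J.~Ding, Y.~Wu, J.~Xu, and D.~Yang. The planted matching problem: Sharp threshold and infinite-order phase transition. arXiv:2103.09383.

\bibitem{DFJ} M.~Dyer, A.~Frieze, and M.~Jerrum. Approximately counting Hamilton paths and cycles in dense graphs. \emph{SIAM Journal on Computing}, 27, 1998.

\bibitem{Edm} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. \emph{Journal of Research of the National Bureau of Standards}, 69B, 1965.

\bibitem{FJMRW} A.~Frieze, M.~Jerrum, M.~Molloy, R.~Robinson, and N.~Wormald. Generating and counting Hamilton cycles in random regular graphs. \emph{Journal of Algorithms}, 21, 1996.

\bibitem{GSXYa} J.~Gaudio, C.~Sandon, J.~Xu, and D.~Yang. Phase transitions in planted $k$-factor recovery. arXiv:2503.08984.

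\bibitem{GSXYb} J.~Gaudio, C.~Sandon, J.~Xu, and D.~Yang. Finding planted cycles in a random graph. arXiv:2511.04058.

\bibitem{HL} Z.~Hou and J.~Liu. Recovery thresholds for hidden weighted sparse graphs. arXiv:2606.14335.

\bibitem{Jer} M.~Jerrum. Large cliques elude the Metropolis process. \emph{Random Structures \& Algorithms}, 3, 1992.

\bibitem{JS} M.~Jerrum and A.~Sinclair. Approximating the permanent. \emph{SIAM Journal on Computing}, 18, 1989.

\bibitem{JSV} M.~Jerrum, A.~Sinclair, and E.~Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. \emph{Journal of the ACM}, 51, 2004.

\bibitem{JVV} M.~Jerrum, L.~Valiant, and V.~Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoretical Computer Science}, 43, 1986.

\bibitem{Law} E.~Lawler. A procedure for computing the $K$ best solutions to discrete optimization problems and its application to the shortest path problem. \emph{Management Science}, 18, 1972.

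\bibitem{LM} C.~Liu and B.~Meng. A simplified proof of the FPRAS for counting perfect matchings. arXiv:2610.26803.

\bibitem{McQ} C.~McQuillan. Approximating Holant problems by winding. arXiv:1301.2880.

\bibitem{MGMB} P.~Medvedev, K.~Georgiou, G.~Myers, and M.~Brudno. Computability of models for sequence assembly. In \emph{WABI}, 2007.

\bibitem{MMX} M.~Moharrami, C.~Moore, and J.~Xu. The planted matching problem: Phase transitions and exact results. \emph{Annals of Applied Probability}, 31, 2021.

\bibitem{MNSSZ} E.~Mossel, J.~Niles-Weed, Y.~Sohn, N.~Sun, and I.~Zadik. Sharp thresholds in inference of planted subgraphs. In \emph{COLT}, 2023.

\bibitem{MBT} A.~Motahari, G.~Bresler, and D.~Tse. Information theory of DNA shotgun sequencing. \emph{IEEE Transactions on Information Theory}, 59, 2013.

\bibitem{OAI} OpenAI. A fully polynomial randomized approximation scheme for perfect matchings in general graphs. Preprint, \texttt{github.com/openai/math}, September 2026.

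\bibitem{SZ} G.~Sicuro and L.~Zdeborov\'a. The planted $k$-factor problem. \emph{Journal of Physics A}, 54, 2021.

\bibitem{Tut} W.~Tutte. A short proof of the factor theorem for finite graphs. \emph{Canadian Journal of Mathematics}, 6, 1954.

\end{thebibliography}

\end{document}
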